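# Morse Relations for Geodesics on Closed Lorentzian Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a closed Lorentzian manifold $(M,g)$ in which every inextendible lightlike geodesic contains a pair of conjugate points. No symmetry, splitting or completeness is assumed. We prove that any two distinct points of $M$ are joined by infinitely many geodesics. Suppose in addition that the universal covering $N$ contains a closed timelike curve, which is automatic unless $\pi_1(M)$ is virtually infinite cyclic. Then the geodesics joining two generic points in a given homotopy class, graded by the Maslov index, satisfy the Morse relations with respect to the homology of the loop space of $N$, *shifted by one degree*. The hypothesis is $C^2$-open and conformally invariant. In dimension at least five, it holds for some metric on every closed manifold that admits a Lorentzian metric.

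## 1. Introduction

Piccione and Tausk [PT1] showed that, for an indefinite metric, the Maslov index of a geodesic takes over the role of the Morse index. Their theorem concerns a single geodesic, and it was meant as the local part of a Morse theory for solutions of non convex Hamiltonian systems. In this paper we supply the global part for an open class of closed Lorentzian manifolds.

Let us recall what is known. On a complete Riemannian manifold, the geodesics joining two non conjugate points satisfy the Morse relations with respect to the homology of the loop space. On a closed one, any two points are joined by infinitely many geodesics [Se]. In Lorentzian geometry a closed manifold need not even be geodesically connected (see the survey [CS]).

Uhlenbeck [Uh] developed a Morse theory for causal geodesics in globally hyperbolic spacetimes. The results that include spacelike geodesics are mainly of two kinds. Those of the first kind use Killing fields to remove the negative directions of the action functional [Ma, GMPT, PT2, CFS, BC]; closed static manifolds are treated in [Sa]. Those of the second kind assume a global splitting $X\times\mathbb R$ and a convexity condition that confines the geodesics to a slab [BFM]. In that setting Abbondandolo and Majer [AM] proved the full Morse relations, and theirs is the closest predecessor of our theorem.

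We replace these hypotheses by a condition on the light rays alone: *every inextendible lightlike geodesic has a pair of conjugate points*. This follows from the familiar hypotheses of the Hawking–Penrose theorem, namely lightlike completeness, the null energy condition and the generic condition [HE].

Our main result is Theorem 3.3.2. Assume that the universal covering $N$ contains a closed timelike curve. Let $x\ne y$ be points of $N$ that are not conjugate and are not joined by a lightlike geodesic. Then, for every field $\mathbb K$,
$$\sum_{\gamma}\lambda^{\mathrm i(\gamma)}=\lambda\sum_{k\ge0}\dim H_k(\Omega N;\mathbb K)\,\lambda^k+(1+\lambda)Q(\lambda).\tag{1.1}$$
Here $\gamma$ runs over the geodesics from $x$ to $y$, $\mathrm i(\gamma)$ is the Maslov index, and $Q$ has coefficients in $\mathbb N\cup\{\infty\}$.

The factor $\lambda$ in front of the Poincaré series does not occur in the Riemannian theory or in [AM], and it cannot be omitted (Example 3.4.3). Thus the geodesic whose existence is forced in each homotopy class has index one rather than zero. As a consequence we obtain Lorentzian versions of the theorems of Hopf–Rinow and Serre (Corollary 3.3.3).

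The action functional has no useful compactness property in this generality. We use instead the microlocal theory of sheaves [KS], through the quantization theorem of [GKS] and the wrapping formula of Kuo [Ku]. Sheaves with causal microsupport were studied for other purposes in [JS].

The hypothesis enters in three ways:

- It produces a smooth family of closed timelike curves, one through each point. Along this family we separate the future cone from the past cone, adapting Tamarkin's half-line projectors [Ta].
- It forces a half-bounded sheaf with lightlike microsupport to be locally constant.
- It gives a large index to the trajectories created by cutting off the Hamiltonian. This use of index growth is familiar in Floer theory [CFO].

The method has limits. It uses the convexity of the timelike cones, so it does not reach metrics of higher index. When $N$ has no closed timelike curve we obtain infinitely many geodesics, but not the Morse relations.

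There are two further sections. Section 2 contains the tools. Subsection 2.1 fixes the notation, and Subsections 2.2 and 2.3 construct the family of timelike loops. Subsection 2.4 collects the facts on sheaves. Subsections 2.5 and 2.6 prove the splitting and the rigidity mentioned above. Section 3 applies these tools to geodesics. Subsection 3.1 contains the index estimate, Subsection 3.2 relates stalks to geodesics, Subsection 3.3 proves the main theorem, and Subsection 3.4 gives examples.

## 2. Timelike Loops and Sheaves

### 2.1. Basic definitions

Let $(M,g)$ be a smooth closed connected Lorentzian manifold of dimension $n\ge3$ and signature $(-,+,\dots,+)$, and let $N$ be its universal covering. After passing to a double covering, which does not change $N$, we fix a unit timelike vector field $X$ on $M$. It defines the future.

Put $\theta=-g(X,\cdot)$. The norm $|\cdot|$ and the words *length*, *distance* and *ball* refer to the Riemannian metric $g+2\theta^2$. The words *proper length* refer to $g$. On $T^*N$ we set
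$$H(p)=g^{-1}(p,p),\qquad J^\pm=\{H\le0,\ \pm p(X)\ge0\},\qquad J=J^+\cup J^-,\qquad \mathcal N=\{H=0\}.$$

The following hypothesis is in force until the end of Subsection 3.3.

**Assumption 2.1.1.** *Every inextendible lightlike geodesic contains a pair of conjugate points.*

A lightlike arc has an interior conjugate pair exactly when its index form is negative on some orthogonal field vanishing at the ends [BEE, Chapter 10]. This is an open condition. By compactness there is a number $\ell_*$ such that every lightlike geodesic arc of length $\ell_*$ has an interior conjugate pair.

For a path of Lagrangian subspaces of $T(T^*N)$, let $\mu$ be its Robbin–Salamon index [RS] relative to the vertical distribution. The sign is chosen so that Riemannian geodesic flows have positive crossings. The symbol $O(1)$ denotes a quantity bounded in terms of $n$ alone.

The index $\mu$ is additive and homotopy invariant. It changes by $O(1)$ under a small perturbation of the path. It also changes by $O(1)$ when another initial Lagrangian is transported by the same linear flow.

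Along a geodesic $\gamma$, transport the vertical space by the linearized flow of $H$. The index of this path, with the initial crossing omitted, is the Maslov index $\mathrm i(\gamma)$ of [PT1]. For timelike $\gamma$ it is non negative.

**Lemma 2.1.2.** *Along a lightlike trajectory of $H$ of length $\ell$, every Lagrangian transported by the linearized flow has $\mu\ge\ell/\ell_*-O(1)$.*

*Proof.* Start with the vertical space. The later crossings are the conjugate points, and they are all positive. By the lightlike Morse index theorem [BEE], their number is the index of the index form on $\gamma'^\perp/\mathbb R\gamma'$. Each subarc of length $\ell_*$ supports a negative direction. ∎

### 2.2. Moving the endpoint of a timelike path

A *timelike path* is piecewise smooth and future pointing. Families of timelike paths are continuous in $W^{1,1}$, and their unit tangent vectors stay in a compact set of timelike vectors. We write $\alpha\sim\beta$ if there is a homotopy through timelike paths with fixed ends.

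Since being timelike is an open condition, a homotopy of one member of a family extends to all nearby members. To see this, replace the paths by finely inscribed geodesic polygons and move the vertices.

**Lemma 2.2.1.** *Let $\ell_0=2\ell_*$. There are $\ell_1,\rho>0$ with the following property. Every timelike path of length $\ell_0$ is homotopic with fixed ends, through timelike paths of length at most $\ell_1$, to a geodesic polygon having an edge of proper length at least $\rho$.*

*Proof.* Replace the path by an inscribed polygon with a large fixed number $m$ of short edges. Its length exceeds $\ell_*$, because $|w|\le\sqrt2\,\theta(w)$ for future causal $w$. By compactness it suffices to treat the timelike polygons near one limiting causal polygon, and we may assume that all edges of the latter are lightlike.

Let $f_j$ be minus the $g$-square of the $j$-th edge, as a function of the interior vertices. A relation $\sum c_j\,df_j=0$ says that at each vertex the incoming and outgoing edges, weighted by the $c_j$, agree. Hence $df_2,\dots,df_m$ are independent. If the polygon has a corner, then $df_1$ is independent of them too.

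If there is no corner, the polygon is a lightlike geodesic, and $f_1$ has a critical point on the common level set of $f_2,\dots,f_m$. The Hessian there is a negative multiple of the index form on orthogonal broken Jacobi fields. It therefore has a positive direction.

In both cases there is a local vector field $Y$ on the space of polygons that preserves the ends and $f_2,\dots,f_m$, and satisfies $Yf_1>0$ or $Y^2f_1>0$. Flow for a fixed short time along $Y$ or $-Y$, choosing a direction in which $f_1$ does not decrease initially. This raises $f_1$ by a definite amount. ∎

**Proposition 2.2.2.** *For all $k$ and $D$ there is a number $\ell(k,D)$ with the following property. Let $\alpha_u$ be a family of timelike paths of length at least $\ell(k,D)$, parametrized by a compact polyhedron of dimension at most $k$. Let $\beta_u$ be a continuous family of $D$-Lipschitz paths on $[0,1]$, with $\beta_u$ starting at the end of $\alpha_u$. Then there is a family of timelike paths $\alpha_{u,t}$, with $\alpha_{u,0}=\alpha_u$, from the initial point of $\alpha_u$ to $\beta_u(t)$.*

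*Proof.* It suffices to do this for one small value $D=\eta(k)$, changing only the final portion of length $(k+1)\ell_0$. The general case follows by repetition.

Divide that portion into $k+1$ arcs of length $\ell_0$. As in Ostrand's description of covering dimension, take a fine open cover of the parameter space with $k+1$ colours, in which sets of the same colour are disjoint. Over each set of colour $j$, apply the homotopy of Lemma 2.2.1 to the $j$-th arc, and cut it off outside a smaller set. The smaller sets can be chosen so that they still cover.

After this, every final portion $\alpha$ has length $S\le(k+1)\ell_1$ and contains an edge of proper length at least $\rho/2$. Parametrize it by length.

The function $m(w)=\theta(w)-|w-\theta(w)X|$ is positive exactly on the future timelike vectors. Let $\phi$ be the flow of $X$. There is a constant $C$ such that, for any function $0\le v(s)\le1$, the velocity $w$ of the path $\phi_{-v(s)}\alpha(s)$ satisfies
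$$m(w)\ge m(\alpha')-v'-Cv.$$
Solve $v'+Cv=\tau\,m(\alpha')$ with $v(0)=0$, and let $\tau$ increase from $0$ to a small fixed value less than $1/2$. The paths remain timelike. We keep their ends fixed by appending the segment of the $X$-orbit of length $v(S)$.

The integral of $m(\alpha')$ has a positive lower bound depending only on $k$. The final value of $v(S)$ therefore has one too. The end of the appended segment can now follow any $\eta(k)$-Lipschitz path, and the segment stays timelike. ∎

By symmetry, the same holds for the initial point.

### 2.3. A closed timelike curve through every point

Parts of the next statement are close to results of Minguzzi [Mi] on spacetimes without lightlike lines. What we need is the smooth family in (1).

**Proposition 2.3.1.**

1. *If $N$ contains a closed timelike curve, there is a smooth map $c:N\times\mathbb R/\mathbb Z\to N$ such that $c(z,0)=z$ and $\partial_tc$ is future timelike.*
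2. *Otherwise $\pi_1(M)$ is virtually infinite cyclic, and any two points of $M$ are joined by infinitely many timelike geodesics.*

*Proof.* (1) Moving the ends of high iterates of the given curve, we join it to any point of $N$ in both directions. So every point lies on a timelike loop $\zeta$. By compactness of $M$, these loops can be chosen to contract through $D$-Lipschitz based loops, with $D$ fixed.

Let $\alpha$ have length at least $\ell(1,D)$, and let $\zeta$ be the loop at its end. We claim that $\alpha\sim\alpha\zeta$. Let $\beta_u$ be a based homotopy from the constant loop to $\zeta^{-1}$, and apply Proposition 2.2.2. Then $\alpha\sim\alpha_{0,1}\sim\alpha_{1,1}$. The paths $\alpha_{1,t}\,\zeta|_{[1-t,1]}$ show that also $\alpha\sim\alpha_{1,1}\zeta$. This proves the claim, and hence $\alpha\sim\alpha\zeta^m$ for all $m\ge0$.

For $z\in M$, let $\alpha_z$ be the $X$-orbit of length $D'=(n+1)\ell(1,D)$ starting at $z$. Divide it into $n+1$ equal arcs. Using a coloured cover of $M$ as before, apply the homotopies $\alpha\sim\alpha\zeta^m$ to these arcs. For large $m$ we obtain a family with the same ends, all of whose members are longer than $\ell(n,D')$.

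Now move each endpoint back to $z$ along the original orbit. The result is a family of contractible timelike loops, one based at each $z\in M$. Replace them by polygons whose vertices depend smoothly on $z$, round the corners without moving the vertices, and lift to $N$.

(2) A timelike path in $N$ of length at least $\ell(0,D)$ has its ends at distance greater than $D$, for otherwise it could be closed up. So the causal curves between two given points have bounded length, and $N$ is globally hyperbolic.

Fix $x\in N$. By Proposition 2.2.2, every $X$-orbit comes from $I^-(x)$ and enters $I^+(x)$. It therefore meets the achronal set $\partial I^+(x)$ exactly once, and $N\cong\partial I^+(x)\times\mathbb R$.

If $z\in I^+(x)$ is at distance at least $\ell(0,D)$ from $x$, then the ball of radius $D$ about $z$ lies in $I^+(x)$. It follows that $\partial I^+(x)$ is compact. So $N$ has two ends, and $\pi_1(M)$ is virtually infinite cyclic. It also follows that $I^+(x)$ contains infinitely many lifts of each point of $M$. The Avez–Seifert theorem [BEE] joins $x$ to each of them by a timelike geodesic. ∎

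### 2.4. Sheaves

Let $\mathrm{Sh}$ be the unbounded derived $\infty$-category of sheaves of $\mathbb K$-vector spaces on $N$. All functors are derived. The symbols $D^{\ge a}$ and $D^{\le a}$ refer to the cohomological grading. For a complex $V$ we write $H_k(V)=H^{-k}(V)$.

We use the estimates of [KS, §5.4 and §6.4] for the microsupport $SS$; see [RoS, GV] for unbounded complexes. With the usual convention, the microsupport of $\mathbb K_B$, for an open ball $B$, contains the outward conormals. Verdier duality $\mathbb D$ detects isomorphisms and satisfies $SS(\mathbb DF)\subset-SS(F)$.

Let $Z$ be a closed cone containing the zero section, and let $\mathrm{Sh}_Z$ be the subcategory of sheaves with $SS\subset Z$. It is closed under limits and colimits, and its inclusion has a left adjoint $L_Z$. We write $L_\pm=L_{J^\pm}$. When $Z$ is the zero section we get the locally constant sheaves $\mathrm{Loc}$, with adjoint $L_0$.

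Fix $x\in N$, and let $\delta=\mathbb K_{\{x\}}$. Then $L_0\delta$ is the free local system at $x$, shifted by $n$:
$$(L_0\delta)_y\simeq C_*(\Omega N;\mathbb K)[n].\tag{2.1}$$

We rely on two theorems. In both, Hamiltonians are smooth off the zero section, positively homogeneous of degree one, and have complete flows.

**Quantization** ([GKS, Theorem 3.7 and Proposition 4.8]; see also [Gu, Ku]). A Hamiltonian $h_s$ with flow $\psi_s$ defines equivalences $\Psi_s$ of $\mathrm{Sh}$. The sheaves $\Psi_sF$ are the slices of one sheaf on $N\times\mathbb R$. Off the zero section, its microsupport consists of the points $(\psi_sp;\,s,-h_s(\psi_sp))$ with $p\in SS(F)$. If $h_s\ge0$ at these points, there are continuation maps $\Psi_sF\to\Psi_{s'}F$ for $s\le s'$. Their cones have microsupport in the support of $h$.

**Wrapping** ([Ku, Theorem 1.2]; see also [KSZ]). The sheaf $L_ZF$ is the colimit, along continuation maps, of the time one images of $F$ under an increasing sequence of non negative Hamiltonians. These Hamiltonians have compact support modulo dilations in the complement of $Z$, and they tend to $+\infty$ there. In particular, the cone of $F\to L_ZF$ has no microsupport in the interior of $Z$.

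**Lemma 2.4.1.** *Suppose that $Z$ is locally an intersection of half-spaces $\{p(Y)\ge0\}$, where the $Y$ are nowhere vanishing vector fields that span the tangent space.*

1. *The category $\mathrm{Sh}_Z$ is stable under truncation. In particular $L_Z\delta\in D^{\le0}$.*
2. *If $F\in\mathrm{Sh}_Z$ and $H^j(F)$ has zero stalks on a dense set, then $H^j(F)=0$.*

*Proof.* In a flow box for $Y$, the condition $SS(F)\subset\{p(Y)\ge0\}$ means that $F$ is pulled back from the topology whose open sets are invariant under a half-line of translations [KS, Proposition 5.2.3]. This pullback is exact, which gives the stability under truncation. Then $\tau^{\ge1}L_Z\delta$ lies in $\mathrm{Sh}_Z$ and receives no non zero map from $\delta$, so it vanishes.

The support of a local section of $H^j(F)$ is stable under the flow of each $Y$ in one direction. If it is not empty, it therefore has interior points. This gives (2). ∎

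The lemma applies to $Z=J^\pm$.

Now let $\psi_s$, $-1\le s\le1$, be a homogeneous Hamiltonian isotopy with $\psi_{-1}=\mathrm{id}$. Assume that $h_s\ge0$ on $\psi_s(T_x^*N)$ for $s\ge0$. A *chord to $y$* is a pair $(s,p)$, with $s\in[0,1]$ and $p$ a unit covector at $x$, such that $\psi_sp$ lies over $y$. Its index $\mu$ is that of the vertical space at $p$, transported from time $-1$ to time $s$.

**Lemma 2.4.2.** *Suppose that no chord to $y$ has $s=0$ or $s=1$. Let $V$ be the stalk at $y$ of the cone of $\Psi_0\delta\to\Psi_1\delta$.*

1. *If $y$ is a regular value of the projection of $(s,p)\mapsto\psi_sp$, then $V$ is an iterated extension of the complexes $\mathbb K[\mu+\frac{n+1}2]$, one for each chord.*
2. *In general, $H_k(V)=0$ unless some chord has $\mu=k+O(1)$.*

*Proof.* The sheaf $\Psi_s\delta$ is simple along $\psi_s(T_x^*N)$. At a regular chord, the front is a smooth hypersurface crossing $y$ with positive normal speed. Microlocally the sheaf is $\mathbb K_O[d]$ there, where $O$ is the open side that expands. By the microlocal Morse lemma, the chord contributes $\mathbb K[d]$ to $V$.

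The shift of a simple sheaf varies as the Maslov index [KS, §7.5]. So $d=\pm\mu+d_0$, with a universal sign and constant. These are determined by [GKS, Example 3.11]:

- The flow of $|p|$ gives $\mathbb K_B[n]$. Here $d=n$ and $\mu=\frac{n-1}2$.
- The flow of $-|p|$ gives $\mathbb K_{\bar B}$, which is microlocally $\mathbb K_{N\setminus\bar B}[1]$. Here $d=1$ and $\mu=-\frac{n-1}2$.

This proves (1). For (2), note that $V$ does not change when $y$ is moved slightly, and move $y$ to a regular value. ∎

### 2.5. Splitting along the loops

In this subsection $N$ contains a closed timelike curve. We regard the map of Proposition 2.3.1 as a periodic map $c:N\times\mathbb R\to N$. Let $q:N\times\mathbb R\to N$ be the projection.

For $E\in\mathrm{Sh}_J$ and an interval $I$, put
$$E_I=q_!\big(c^{-1}E\otimes\mathbb K_{N\times I}\big),\qquad E^+=E_{(-\infty,0]},\qquad E^-=E_{[0,\infty)},\qquad E^0=E_{\mathbb R}.$$
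There is a natural exact triangle
$$E^0\longrightarrow E^+\oplus E^-\longrightarrow E.\tag{2.2}$$

**Lemma 2.5.1.** *We have $E^\pm\in\mathrm{Sh}_{J^\pm}$ and $E^0\in\mathrm{Loc}$. If $E\in\mathrm{Sh}_{J^\pm}$, then $E^\mp=0$.*

*Proof.* For $0\ne p\in J^\pm$, the number $\tau=p(\partial_tc)$ has the sign $\pm$. So $c$ is non characteristic for $E$, and every non zero covector in $SS(c^{-1}E)$ has $dt$-component $\tau\ne0$. At integer times, the component along $N$ is $p$ itself.

Let $I$ be bounded, with integer ends. The estimates for tensor products and proper direct images show that a non zero covector of $SS(E_I)$ can arise only at an end of $I$. There $\tau$ must cancel a covector of $SS(\mathbb K_I)$. For $I=[0,k)$ these covectors are non negative at both ends, and for $I=(-k,0]$ they are non positive. Hence $E_{[0,k)}\in\mathrm{Sh}_{J^-}$ and $E_{(-k,0]}\in\mathrm{Sh}_{J^+}$. Taking colimits over $k$ gives the first assertion.

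The sheaf $E^0$ is the direct image, from $N\times\mathbb R/\mathbb Z$, of $c^{-1}E$ tensored with the local system $\mathbb K[\mathbb Z]$. Here there are no ends, so $E^0$ is locally constant.

Finally, a sheaf on $\mathbb R$ with microsupport in $\{\tau\ge0\}$ has no compactly supported cohomology on $[0,k)$. Hence $E^-=0$ for $E\in\mathrm{Sh}_{J^+}$. The other case is symmetric. ∎

**Proposition 2.5.2.** *We have $L_J\delta\simeq L_+\delta\times_{L_0\delta}L_-\delta$.*

*Proof.* Let $F\in\mathrm{Sh}_{J^+}$. The composite $F^+\to F\to L_-F$ factors through $(L_-F)^+=0$. By (2.2), the unit $F\to L_-F$ then factors through the locally constant sheaf $F^0[1]$. The universal property makes $L_-F$ a retract of $F^0[1]$. So $L_-F$ is locally constant, that is, $L_-F=L_0F$. Likewise $L_+=L_0$ on $\mathrm{Sh}_{J^-}$.

It follows that the map from $\delta$ to the fibre product becomes an isomorphism under both $L_+$ and $L_-$. Its cone is thus left orthogonal to $\mathrm{Sh}_{J^+}$ and to $\mathrm{Sh}_{J^-}$. By (2.2) it is left orthogonal to $\mathrm{Sh}_J$. Since the fibre product lies in $\mathrm{Sh}_J$, it is $L_J\delta$. ∎

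**Lemma 2.5.3.** *If $F\in\mathrm{Sh}_{J^\pm}$ and $L_0F=0$, then $L_0\mathbb DF=0$.*

*Proof.* Fix $z\in N$ and put $\zeta=c(z,\cdot):S^1\to N$. We first prove that, for every $G\in\mathrm{Sh}_{J^\pm}$,
$$\Gamma(S^1;\zeta^{-1}G)\simeq(L_0G)_z\oplus(L_0G)_z[-1].\tag{2.3}$$
For locally constant $G$ this holds because $\zeta$ is contractible. So it suffices to show that the left side vanishes when $L_0G=0$.

Take the sign $+$. Then $G_{[-k,\infty)}=0$, and therefore $G_{(-k,\infty)}\simeq G[-1]$. The sheaf $G^0$ is the colimit of these sheaves. Each map $G[-1]\to G^0$ vanishes, because $G^0$ is locally constant and $L_0G=0$. Hence $G^0=0$. The complex $\Gamma(S^1;\zeta^{-1}G)$ is the cone of an endomorphism of $G^0_z$, by the exact sequence $0\to\mathbb K[\mathbb Z]\to\mathbb K[\mathbb Z]\to\mathbb K\to0$. This proves (2.3).

Since $\zeta$ is non characteristic, $\Gamma(S^1;\zeta^{-1}\mathbb DF)$ is a shift of the dual of $\Gamma(S^1;\zeta^{-1}F)$. Now apply (2.3) to $F$ and to $\mathbb DF$. ∎

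### 2.6. Sheaves with lightlike microsupport

**Proposition 2.6.1.** *Let $F\in D^{\ge a}$ have microsupport in $\mathcal N$ over an open set $O$. Suppose that all lightlike geodesics through $y$ remain in $O$. Then each sheaf $H^j(F)$ is locally constant in some neighbourhood of $y$.*

*Proof.* Let $\psi_s$ be the flow of $h=H/|p|$. On $\mathcal N$ it is a reparametrized geodesic flow. Given a large number $m$, Lemma 2.1.2 provides $T$ such that every lightlike trajectory of duration $T$ has index at least $m$. Choose a neighbourhood $O'$ of $y$ such that these trajectories remain over $O$ when they start over $O'$.

Let $B\subset O'$ be a small ball and let $z\in\partial B$. We claim that
$$H^i(\Gamma_{N\setminus B}F)_z=0\qquad\text{for } i<a+m-O(1).\tag{2.4}$$
This is clear unless the outward conormal $p$ at $z$ is lightlike, so assume that it is.

Push $\partial B$ outward near $z$ by a $C^1$-small bump. Call the resulting domain $B'$, and put $G=\mathbb K_{B'\setminus B}$. The stalk in (2.4) is the colimit of $\mathrm{Hom}(G,F)$ as the bump shrinks. For small bumps, $\Psi_sG$ has small support in $O$ and microsupport close to the ray of $\psi_sp$, for $0\le s\le T$.

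The complex $\mathrm{Hom}(\Psi_sG,F)$ does not depend on $s$. Indeed, by [KS, Corollary 6.4.5], a covector $\tau\,ds$ in the microsupport of this family is a limit $\tau=\lim h(z_i',p_i')$, where
$$(z_i,p_i)\in SS(F),\qquad p_i-p_i'\to0,\qquad |z_i-z_i'|\,|p_i|\to0.$$
Since $h$ is homogeneous of degree one and $h(z_i,p_i)=0$, we get $\tau=0$.

Next, $\mathbb K_B[n]$ is obtained from the skyscraper sheaf at the centre of $B$ by the flow of $|p|$. So $\Psi_TG[n]$ is a cone of the kind considered in Lemma 2.4.2, and its regular chords have index at least $m-O(1)$. By Sard's theorem and Lemma 2.4.1(2), $\Psi_TG\in D^{\le-m+O(1)}$. This proves (2.4).

By (2.4), the local cohomology of the lowest sheaf $H^a(F)$ vanishes in degrees $0$ and $1$ at the boundary of every small ball in $O'$. Its sections therefore extend uniquely across these spheres, so it is locally constant on $O'$. Then $\tau^{>a}F$ satisfies (2.4) as well. Repeating the argument, we reach any given degree $j$, provided that $m$ was large enough. ∎

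## 3. Applications to Geodesics

In this section $U$ is one of the three open cones
$$\Sigma=\{H>0\},\qquad \mathrm{int}\,J^+,\qquad \mathrm{int}\,J^-,$$
and $\kappa=\pm1$ is the sign of $H$ on $U$. The trajectories of $\sqrt{|H|}$ in $U$ are, respectively, the spacelike, future timelike and past timelike geodesics, parametrized by proper length. We call them geodesics *of type $U$*. Put
$$K_U=\mathrm{cone}\big(\delta\to L_{T^*N\setminus U}\,\delta\big).$$

### 3.1. The index estimate

Let $\chi$ be a smooth non decreasing function that vanishes on $(-\infty,1]$, equals $e^{-1/(v-1)}$ for $v$ slightly greater than $1$, and equals $1$ on $[2,\infty)$. Put $\sigma=|H|/|p|^2$ and
$$h_\varepsilon=\sqrt{|H|}\;\chi(\sigma/\varepsilon)\ \text{ on }U,\qquad h_\varepsilon=0\ \text{ elsewhere}.$$
These Hamiltonians increase to $\sqrt{|H|}$ on $U$ as $\varepsilon\downarrow0$. They are lifted from $M$, so their flows are complete and have bounded speed. The index $\mu$ of a trajectory is that of the transported vertical space.

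**Proposition 3.1.1.** *There are $c,C,\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$, every trajectory of $h_\varepsilon$ in $\{h_\varepsilon>0\}$, of duration $a$ and length $\ell$, satisfies*
$$\kappa\mu\ge c\,\ell-C(1+a).$$
*If $U$ is timelike, then also $\mu\le C$.*

*Proof.* By homogeneity we may work on $\{h_\varepsilon=1\}$. This hypersurface is given by $\sigma=\sigma_\varepsilon(|p|)$, where $\sigma_\varepsilon(r)$ solves $\sigma\chi(\sigma/\varepsilon)^2=r^{-2}$. The scaling $\sigma_\varepsilon(r)=\varepsilon\sigma_1(\sqrt\varepsilon\,r)$ and the choice of $\chi$ give, uniformly in $\varepsilon$,
$$|(r\partial_r)^j\sigma_\varepsilon|\le C\sigma_\varepsilon\qquad(j=1,2).\tag{3.1}$$
The trajectory is a positive reparametrization of a trajectory of
$$G=\kappa H-|p|^2\sigma_\varepsilon(|p|).$$

The transported vertical space is the sum of the radial line and a Lagrangian subspace of the contact hyperplane, and $\mu$ is the index of the latter. Replacing the radial line by the line of the flow changes no crossing. The new Lagrangian is invariant under the linearized flow of $G$, so we may use that flow to estimate $\mu$.

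For small $\varepsilon$ we have $|\partial_pG|\ge c|p|$. Hence $\log|p|$ is a uniformly Lipschitz function of length. By (3.1), so is $\log\sigma$.

Fix a length $\ell_2$ that is large compared with $\ell_*$. Divide the trajectory into arcs of length $\ell_2$ and one shorter remainder. Let $\rho_0>0$ be small.

Suppose first that $\sigma<\rho_0$ along an arc. Rescale the fibres so that $|p|=1$ at its start. By (3.1), $G$ becomes $C^2$-close to $\kappa H$, and the arc is close to a lightlike trajectory. Lemma 2.1.2 shows that this arc contributes at least $1$ to $\kappa\mu$.

On every other arc $\sigma\ge\rho_1$, for a constant $\rho_1>0$. If $2\varepsilon_0<\rho_1$, such an arc is a geodesic of type $U$, and modulo deck transformations it belongs to a fixed compact family. So it takes a definite amount of time, and it contributes at least $-C$. If $U$ is timelike it contributes at least $0$, because the crossing forms are then definite.

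The remainder contributes a bounded amount. Adding the contributions gives both inequalities. ∎

**Corollary 3.1.2.** *Let $y\ne x$ and $\varepsilon_j\to0$. Let $\Gamma_j$ be trajectories of $h_{\varepsilon_j}$ from $x$ to $y$, with bounded duration and with $\kappa\mu$ bounded above. After passing to a subsequence, one of the following holds.*

1. *The $\Gamma_j$ are geodesics, and they converge to a geodesic of type $U$.*
2. *Their projections converge to a lightlike geodesic $\gamma$ from $x$ to $y$, and $\kappa\mu(\Gamma_j)=\mathrm i(\gamma)+O(1)$.*

*Proof.* The lengths are bounded. So, along a subsequence, $\sigma$ either stays away from zero or tends to zero uniformly. In the second case the rescaled Hamiltonians $G$ converge to $\kappa H$ in $C^2$. ∎

For a geodesic $\gamma$ of type $U$, the linearized flow on the contact hyperplane is the Jacobi equation on $\gamma'^\perp$. The initial crossing contributes half the signature of $\kappa g$ on $\gamma'^\perp$, and the later crossings contribute $\kappa\,\mathrm i(\gamma)$. The degree $d(\gamma)=\mu+\frac{n+1}2$ of Lemma 2.4.2 is therefore
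$$d(\gamma)=\begin{cases}\mathrm i(\gamma)+n-1&\text{if $\gamma$ is spacelike},\\ 1-\mathrm i(\gamma)&\text{if $\gamma$ is timelike}.\end{cases}\tag{3.2}$$

### 3.2. Counting geodesics

We use formal series in $\lambda^{\pm1}$ with coefficients in $\mathbb N\cup\{\infty\}$. We write $A\succeq B$ if $A=B+(1+\lambda)Q$ for such a series $Q$. This relation is transitive and compatible with countable sums.

For a complex $V$, put $\mathfrak P(V)=\sum_k\dim H_k(V)\lambda^k$. If the series $A$ counts a basis of $V$, then $A\succeq\mathfrak P(V)$.

**Definition 3.2.1.** A point $y\ne x$ of $N$ is *regular* if no lightlike geodesic joins $x$ to $y$, and $y$ is not conjugate to $x$ along any geodesic.

By Sard's theorem, the regular points form a residual set of full measure.

**Proposition 3.2.2.** *Let $y\ne x$.*

1. *If $y$ is regular, then $\sum_\gamma\lambda^{d(\gamma)}\succeq\mathfrak P((K_U)_y)$. The sum runs over the geodesics of type $U$ from $x$ to $y$.*
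2. *If $H_k((K_\Sigma)_y)\ne0$, then some spacelike or lightlike geodesic from $x$ to $y$ has index $k+O(1)$.*
3. *If $U=\mathrm{int}\,J^\pm$, then $K_U\in\mathrm{Sh}_{J^\pm}$, and $K_U\in D^{\ge a}$ for some $a$.*

*Proof.* Choose $\varepsilon_j\downarrow0$. The durations of the trajectories of $h_{\varepsilon_j}$ from $x$ to $y$ are critical values of countably many local generating functions, so they form a null set. Choose $0=a_0<a_1<\cdots\to\infty$ avoiding all these sets.

Let $F_{ij}$ be the image of $\delta$ under the time $a_i$ flow of $h_{\varepsilon_j}$. Cutting off the Hamiltonians far from $x$ does not change these sheaves. So the wrapping formula gives $L_{T^*N\setminus U}\delta=\operatorname{colim}F_{ij}$. Put $V_{ij}=(F_{ij})_y$ and $V_i=\operatorname{colim}_jV_{ij}$. Then $V_0=0$ and $(K_U)_y=\operatorname{colim}V_i$.

(1) Fix $i$ and $m$. By Corollary 3.1.2, for all small $\varepsilon$, the trajectories of $h_\varepsilon$ from $x$ to $y$ with duration at most $a_{i+1}$ and $\kappa\mu\le m$ are exactly the geodesics of type $U$ with these bounds. These geodesics are finite in number, they are regular chords, and none has duration $a_i$ or $a_{i+1}$.

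Apply Lemma 2.4.2(2) to the isotopies obtained by decreasing $\varepsilon$ at the fixed times $a_i$ and $a_{i+1}$. For large $j$, the maps $V_{ij}\to V_i$ and $V_{i+1,j}\to V_{i+1}$ are then isomorphisms on $H_k$ in the range $\kappa k\le m-O(1)$.

Next apply Lemma 2.4.2(1) to the flow of $h_{\varepsilon_j}$ on $[a_i,a_{i+1}]$, at a regular value close to $y$. The cone of $V_{ij}\to V_{i+1,j}$ is represented by a finite complex. In the same range of degrees, its basis consists of the geodesics whose proper length lies between $a_i$ and $a_{i+1}$.

Letting $m\to\infty$, we obtain all the Morse inequalities for the cone of $V_i\to V_{i+1}$. That is,
$$\sum_{\gamma}\lambda^{d(\gamma)}\succeq\mathfrak P\big(\mathrm{cone}(V_i\to V_{i+1})\big),$$
where the sum is over those geodesics. The colimit of the $V_i$ is represented by a complex whose basis is the union of bases for the homologies of these cones. Summing over $i$ proves (1).

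(2) For some $i$ and all large $j$ we have $H_k(V_{ij})\ne0$. Apply Lemma 2.4.2(2), and then Corollary 3.1.2.

(3) The cone of $\delta\to F_{ij}$ lies in $\mathrm{Sh}_{J^\pm}$. All its chords have $\mu\le C$. By Lemmas 2.4.2(1) and 2.4.1(2), it lies in $D^{\ge a}$, with $a$ independent of $i$ and $j$. Both properties pass to the colimit. ∎

### 3.3. The Morse relations

Put
$$C_\pm=\mathbb D\big(K_{\mathrm{int}\,J^\mp}[-1]\big)\in\mathrm{Sh}_{J^\pm}.$$
The following decomposition links the spacelike geodesics, the timelike geodesics and the loop space.

**Proposition 3.3.1.** *If $N$ contains a closed timelike curve, then*
$$L_J\delta\simeq L_0\delta\oplus C_+\oplus C_-.$$

*Proof.* Dualizing $K_{\mathrm{int}\,J^-}[-1]\to\delta$ gives a map $\delta\to C_+$ whose cone has no microsupport in $\mathrm{int}\,J^+$. This map factors through $\delta\to L_+\delta$, which has the same property. Hence the fibre $A$ of $L_+\delta\to C_+$ has microsupport in $\mathcal N$.

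By Lemma 2.4.1 and Proposition 3.2.2(3), $A\in D^{\le b}$ for some $b$. Thus $\mathbb DA\in D^{\ge-b-n}$, and Proposition 2.6.1 shows that $\mathbb DA$ is locally constant.

Then $A$ is locally constant too. Indeed, let $e$ be the map from a ball to a point. On that ball, the unit $A\to e^!e_!A$ is dual to the isomorphism $e^{-1}e_*\mathbb DA\to\mathbb DA$.

We have $L_0K_U=0$ by the definition of $K_U$. Lemma 2.5.3 gives $L_0C_+=0$. Applying $L_0$ to the triangle $A\to L_+\delta\to C_+$, we see that the composite $A\to L_+\delta\to L_0\delta$ is an isomorphism.

Consequently $L_+\delta\simeq L_0\delta\oplus C_+$, compatibly with the maps to $L_0\delta$. The same holds with the sign $-$, and Proposition 2.5.2 concludes the proof. ∎

We can now state the main result with all its hypotheses.

**Theorem 3.3.2 (Morse relations).** *Let $(M,g)$ be a closed connected Lorentzian manifold in which every inextendible lightlike geodesic has a pair of conjugate points. Suppose that the universal covering $N$ contains a closed timelike curve; this is the case if $\pi_1(M)$ is not virtually infinite cyclic. Let $x\ne y$ be points of $N$, let $\mathbb K$ be a field, and put $b_k=\dim H_k(\Omega N;\mathbb K)$.*

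1. *Suppose that $y$ is regular. Then there is a series $T$ such that the geodesics from $x$ to $y$ satisfy*
$$\sum_{\gamma\ \mathrm{timelike}}\lambda^{\mathrm i(\gamma)}\succeq T,\qquad\sum_{\gamma\ \mathrm{spacelike}}\lambda^{\mathrm i(\gamma)}\succeq\lambda\Big(T+\sum_kb_k\lambda^k\Big).$$
*In particular (1.1) holds, and for each $k$ there are at least $b_k$ spacelike geodesics of index $k+1$.*
2. *For every $y\ne x$ and every $k$ with $b_k\ne0$, some spacelike or lightlike geodesic from $x$ to $y$ has index $k+O(1)$.*

*Proof.* The assertion about $\pi_1(M)$ is Proposition 2.3.1(2). Put
$$T=\lambda^{-n}\,\mathfrak P\big((C_+\oplus C_-)_y\big).$$
Since $(K_\Sigma)_y=(L_J\delta)_y$, Proposition 3.3.1 and (2.1) give
$$\mathfrak P((K_\Sigma)_y)=\lambda^n\Big(T+\sum_kb_k\lambda^k\Big).$$
Part (2) and the spacelike relation now follow from Proposition 3.2.2 and (3.2).

For the timelike relation, let $W=K_{\mathrm{int}\,J^\mp}[-1]$. Over $N\setminus\{x\}$ its microsupport lies in $\mathcal N$. Since $y$ is regular, no lightlike geodesic through $y$ meets $x$. By Propositions 3.2.2(3) and 2.6.1, each truncation $\tau^{\le j}W$ is constant near $y$. Letting $B$ run over the small balls about $y$, we obtain
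$$(C_\pm)_y=\operatorname*{colim}_B\Gamma_c(B;W)^*\simeq(W_y)^*[n].$$
By Proposition 3.2.2(1) and (3.2), $\sum\lambda^{-\mathrm i(\gamma)}\succeq\mathfrak P(W_y)$, where $\gamma$ runs over the geodesics of type $\mathrm{int}\,J^\mp$. Dualizing and adding the two signs gives the timelike relation.

The sum of the two relations is (1.1), because the term $(1+\lambda)T$ is absorbed in $(1+\lambda)Q$. ∎

**Corollary 3.3.3.** *Let $(M,g)$ be a closed connected Lorentzian manifold in which every inextendible lightlike geodesic has a pair of conjugate points. Then $M$ is geodesically connected, and any two distinct points are joined by infinitely many geodesics.*

*Proof.* If $N$ has no closed timelike curve, apply Proposition 2.3.1(2).

Otherwise, Theorem 3.3.2(2) with $k=0$ gives a geodesic in every homotopy class of paths between the two points. This settles the case where $\pi_1(M)$ is infinite.

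If $\pi_1(M)$ is finite, then $N$ is closed and simply connected, so $b_k\ne0$ for infinitely many $k$ [Se]. The geodesics given by the theorem then have unbounded index. ∎

### 3.4. Examples

**Example 3.4.1.** A complete lightlike geodesic has conjugate points if $\mathrm{Ric}(\gamma',\gamma')\ge0$ along it and the curvature operator on $\gamma'^\perp/\mathbb R\gamma'$ does not vanish identically [HE, Proposition 4.4.5]. So Assumption 2.1.1 holds for every lightlike complete closed spacetime that satisfies the null energy condition and the generic condition.

The assumption is conformally invariant. It is also $C^2$-open, by the compactness argument of Subsection 2.1. It therefore holds in a neighbourhood of each metric conformal to one of these, whether or not the new metrics are complete.

**Example 3.4.2.** Every closed manifold of dimension $n\ge5$ that admits a Lorentzian metric admits one satisfying Assumption 2.1.1. So does every closed orientable three-manifold. We use the widening of the cones by which Nardmann [Na] realized the energy conditions.

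Choose a hyperplane field $\mathcal D=\ker\vartheta$, with $\vartheta$ defined up to sign, such that $d\vartheta|_{\mathcal D}$ vanishes nowhere. For $n\ge5$ a generic hyperplane field has this property, since $\binom{n-1}2>n$. For $n=3$ take a contact structure.

Choose a positive definite metric $g_{\mathcal D}$ on $\mathcal D$, extend it by zero on a complementary line field, and put
$$g_\epsilon=g_{\mathcal D}-\epsilon^{-2}\vartheta^2.$$
Take adapted coordinates $(u,t)\in\mathbb R^{n-1}\times\mathbb R$ at a point, and rescale them by $(\epsilon,\epsilon^2)$. As $\epsilon\to0$, the metric $\epsilon^{-2}g_\epsilon$ converges smoothly, uniformly in the point, to
$$g_F=|du|^2-\big(dt+\tfrac12F(u,du)\big)^2.$$
Here $F=d\vartheta|_{\mathcal D}$ ranges over a compact set of non zero constant two-forms.

Each $g_F$ is complete, since the horizontal and vertical speeds of its geodesics are constant. Its Ricci tensor has no mixed terms, and for horizontal $Y$
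$$\mathrm{Ric}(\partial_t,\partial_t)=\tfrac14\sum_{i,j}F_{ij}^2,\qquad\mathrm{Ric}(Y,Y)=\tfrac12|F(Y,\cdot)|^2.$$
So all its lightlike geodesics have conjugate pairs. By compactness and openness, the same is true of $g_\epsilon$ for small $\epsilon$.

**Example 3.4.3.** The shift in (1.1) can be checked by hand. Take $n=3$ and $F=du_1\wedge du_2$ in the preceding example. Then $g_F$ is a left invariant metric on the Heisenberg group $N$, and it descends to compact quotients.

A geodesic from the origin, with vertical speed $\omega$, projects to a circular arc that turns through the angle $\omega$ in unit time. If the chord has length $r>0$, the final height is
$$t=\omega-r^2\,\frac{\omega-\sin\omega}{8\sin^2(\omega/2)}.$$
For large $r$, the equation $t=0$ has the single solution $\omega=0$. The corresponding horizontal segment has exactly one conjugate point, at distance $\sqrt{12}$, and its signature is $+1$.

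So these two points are joined by exactly one geodesic, and its index is one. Since $N$ is contractible, (1.1) holds with $Q=0$. The unshifted relation fails.

**Example 3.4.4.** Assumption 2.1.1 cannot be replaced by completeness. A compact quotient of $\mathrm{SL}(2,\mathbb R)$ with its bi-invariant metric is complete, and its fundamental group is not virtually cyclic. Its lightlike geodesics have no conjugate points. Its universal covering is anti-de Sitter space, which is not geodesically connected [HE].
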